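\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\KRS}{\mathrm{KRS}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Pluriclosed flow on toric manifolds]{Convergence of Generalized K\"ahler--Ricci Flow and Pluriclosed Flow on Toric Manifolds}
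\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pluriclosed flow from an arbitrary torus-invariant pluriclosed metric on a compact toric K\"ahler manifold. We first show that, in moment coordinates, the metric stays uniformly equivalent to the Guillemin metric of the shrinking polytope. We deduce that the singularity is of Type I, and that at each point of the final polytope the rescaled flow converges exponentially to the product of a shrinking K\"ahler--Ricci soliton and a flat factor. This removes the Fano, cohomological and generalized K\"ahler hypotheses from a theorem of Huang--Zhu. In their setting it also gives explicit automorphisms and the optimal exponential rate, with no condition on the Futaki invariant.
\end{abstract}

\maketitle

\section{Introduction}

A Hermitian form $\omega$ on a complex manifold $(M,J)$ is pluriclosed if $dd^c\omega=0$. Its torsion $\cH=-d^c\omega$ is then closed. Every generalized K\"ahler structure $(g,I,J)$ gives such a form. Streets--Tian introduced the pluriclosed flow \cite{ST1} and proved that it preserves generalized K\"ahler geometry \cite{ST3}.

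Let $(M^m,J,\T)$ be a compact toric K\"ahler manifold. By the $\partial\bar\partial$-lemma and $H^{2,0}(M)=0$, a pluriclosed metric $\omega$ is the $(1,1)$-part of a unique closed real form $F=\omega+\beta+\bar\beta$, with $\beta$ of type $(2,0)$. The flow is
\begin{equation}\label{flow}
 \partial_tF=-2\rho^B(\omega),
\end{equation}
where $\rho^B$ is the Bismut--Ricci form. If $I=-F^{-1}J^*F$ is integrable, then $F$ is a generalized K\"ahler structure of symplectic type and \eqref{flow} is the generalized K\"ahler--Ricci (KR) flow. By a theorem of Streets \cite{St3}, the solution exists on $[0,T)$, where $T$ is the first time at which $[F_0]-4\pi t\,c_1(M)$ fails to be a K\"ahler class.

Suppose that $M$ is Fano, $[F_0]=2\pi c_1(M)$, and $F_0$ is a $\T$-invariant generalized K\"ahler structure of symplectic type. Apostolov--Streets--Ustinovskiy \cite{ASU} reduced the normalized flow to a scalar equation and conjectured that it converges, modulo automorphisms, to the KR soliton of \cite{WZ}. Huang--Zhu \cite{HZ} proved this, with exponential convergence when the Futaki invariant vanishes. The K\"ahler case is due to Zhu \cite{Zhu}; see \cite{PSSW} for exponential convergence to solitons in that case.

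In other classes the manifold need not shrink to a point, and the singularity models may be noncompact. For the KR flow, the Type I curvature bound is known on surfaces \cite{CHM,CCHZ,XZ} and under a circle-bundle ansatz \cite{FT}, and Jian--Song \cite{JiS} proved the Type I bound for the scalar curvature. For uniqueness and existence of noncompact toric shrinking solitons, see \cite{Cif,WZ2}.

In this paper we treat every invariant pluriclosed metric, in every class. Let $D_1,\dots,D_d$ be the toric divisors, with primitive normals $\nu_r\in\ft=\operatorname{Lie}(\T)$. The moment polytope of $F_t$ is
\[
 P_t=\{x\in\ft^*:L_r(x,t)\geq0\text{ for all }r\},\qquad L_r(x,t)=\ip{\nu_r,x}+a_r-2t .
\]
For $x_0\in P_T$, let $\cI=\{r:L_r(x_0,T)=0\}$. Let $\ft_\cI$ be the span of the corresponding normals, put $k=m-\dim\ft_\cI$, and set
\[
 Q=\{x\in\ft_\cI^*:\ip{\nu_r,x}\geq-1\text{ for }r\in\cI\}.
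\]
This is the polyhedron of a toric manifold $N$, and $M\setminus\bigcup_{r\notin\cI}D_r\cong N\times(\C^*)^k$. Let $\xi\in\ft_\cI$ be the minimizer of $\int_Qe^{\ip{\xi,x}}dx$. We write $\gamma_a\in\T^\C$ for the translation by $a\in\ft$ in logarithmic coordinates, and define the normalized time $s$ by $e^{-2s}=2(T-t)$.

\begin{theorem}\label{thm:main}
Let $F_t$ solve \eqref{flow} on a compact toric K\"ahler manifold, starting from any $\T$-invariant pluriclosed metric.

i) The singularity is of Type I: $|\Rm|+|\cH|^2\leq C/(T-t)$ on $M\times[0,T)$.

ii) Let $x_0\in P_T$. There are a complete shrinking KR soliton $\omega_{\KRS}$ on $N$, a constant symplectic form $F_{\C^k}$ taming the complex structure of $\C^k$, a vector $a\in\ft$ and a number $\alpha>0$ with the following property. The maps
\[
 \Phi_s:N\times\C^k\to M,\qquad \Phi_s(p,w)=\gamma_{a+s\xi}\bigl(p,\exp(e^{-s}w)\bigr),
\]
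satisfy, for each compact set $\mathcal K$ and each $l$,
\[
 \bigl\|e^{2s}\Phi_s^*F_t-(\omega_{\KRS}+F_{\C^k})\bigr\|_{C^l(\mathcal K)}\leq C_{\mathcal K,l}\,e^{-\alpha s},
\]
and the moment map of $F_t$ tends to $x_0$ on $\Phi_s(\mathcal K)$. Up to translation, $\omega_{\KRS}$ depends only on $Q$.

iii) Suppose that $M$ is Fano and $[F_0]=2\pi c_1(M)$. Then $\widehat F_s=e^{2s}F_t$ is the normalized flow, and there is a KR soliton $\omega_{\KRS}$ on $M$ with
\[
 \|\gamma_{s\xi}^*\widehat F_s-\omega_{\KRS}\|_{C^l(M)}\leq C_l\,e^{-\kappa s},\qquad \kappa=\min\{2,\Lambda_*-2\}.
\]
Here $\Lambda_*$ is the least eigenvalue greater than $2$ of $-\Delta_\xi=-\Delta-\nabla\ip{\xi,x}$ on invariant functions, computed for $\omega_{\KRS}$. If $m\geq2$, no choice of automorphisms in $\T^\C$ gives a larger exponent for all initial data, even among generalized K\"ahler structures of symplectic type.
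\end{theorem}

For structures of symplectic type, $g$, $I$ and the $b$-field are algebraic functions of $F$, and $\xi=0$ when the Futaki invariant vanishes. So part iii) contains the main theorem of \cite{HZ}. By Remark~\ref{rem:points}, part ii) describes the blow-up at every point of $M$. Our proofs use torus invariance throughout, and we do not determine the best $\alpha$ in ii).

Theorem~\ref{thm:main} rests on the following a priori estimate. Let $K_\nu$ be the vector field generated by $\nu\in\ft$. Put $H(\nu,\nu')=g(K_\nu,K_{\nu'})$ and $U=H^{-1}$. In the K\"ahler case $U$ is the Hessian of the symplectic potential.

\begin{theorem}\label{thm:metric}
There is a constant $C$ such that, for all $t<T$ and $x\in P_t^\circ$,
\[
 C^{-1}\sum_r\frac{\nu_r\otimes\nu_r}{L_r(x,t)}\leq U(x,t)\leq C\sum_r\frac{\nu_r\otimes\nu_r}{L_r(x,t)}.
\]
\end{theorem}

A general pluriclosed metric has no scalar potential, so the Mabuchi functional of \cite{ASU,HZ} is not available. We use instead that the moment map and the logarithmic coordinates both solve the heat equation, and that each is a monotone function of the other. Perelman's entropy \cite{Per}, in the form given by Streets \cite{St2} (see also Li \cite{Li}), forces the conjugate heat kernel to spread out in the polytope. Monotonicity converts this into the upper bound for $U$. We identify the limit with the Ding functional, as in Berman--Berndtsson \cite{BB}. The rate comes from an integrability argument of the type introduced by Allard--Almgren \cite{AA}.

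Section~2 collects the basic formulas. Theorem~\ref{thm:metric} is proved in Section~3 and the curvature bound in Section~4. Section~5 identifies the blow-up limits, and Section~6 completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}

We use $dd^c=2\ii\partial\bar\partial$, $\Delta^C=2g^{\bar ji}\nabla^C_i\nabla^C_{\bar j}$ and $\Box=\partial_t-\Delta^C$. A function is \emph{caloric} if $\Box f=0$. Constants $c,C>0$ may depend on the initial data, but not on the point or the time. We write $A\simeq B$ if $cB\leq A\leq CB$.

\subsection{Evolution equations and local estimates}

After pullback by the flow of the Lee vector field, \eqref{flow} becomes the generalized Ricci flow $\partial_tg=-2\Ric+\frac12\cH^2$, and $\Box$ becomes the Riemannian heat operator \cite{ST2}. By the Bochner formula,
\begin{equation}\label{bochner}
 \Box|df|^2\leq-2|\nabla^2f|^2\qquad\text{if }\Box f\text{ is constant}.
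\end{equation}
We also use the standard formulas (see \cite{St1} and \cite[Chapter 9]{GS})
\begin{equation}\label{beta}
 \partial_t\beta=\Delta^C\beta,\qquad \Box|\beta|^2\leq-c|\cH|^2,\qquad
 \Box\log\det(g_{i\bar j})\leq C|\cH|^2,
\end{equation}
the last in any holomorphic chart. In particular $|\beta|\leq C$.

\begin{theorem}[Jordan--Streets \cite{JS}]\label{thm:JS}
Let $F$ solve \eqref{flow} on $\mathbb B\times[0,\tau]$, where $\mathbb B\subset\C^m$ is a ball. Suppose that $A^{-1}g_{\rm Euc}\leq g\leq Ag_{\rm Euc}$ and $|\beta|\leq A$. Then each derivative of $F$ is bounded on $\frac12\mathbb B\times[\tau/2,\tau]$ in terms of $A$, $\tau$, its order and the radius.
\end{theorem}

The conjugate heat kernel based at $(q,t_1)$ is the family of probability measures $\mu_t=v\,dV$, $t<t_1$, with $\frac d{dt}\int f\,d\mu_t=\int\Box f\,d\mu_t$ and $\mu_t\to\delta_q$ as $t\to t_1$. By \eqref{beta},
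\begin{equation}\label{torsion}
 \int_0^{t_1}\!\!\int|\cH|^2d\mu_t\,dt\leq C.
\end{equation}

\begin{lemma}\label{lem:entropy}
With $\tau=t_1-t$, we have $-\int\log v\,d\mu_t\geq m\log\tau-C$.
\end{lemma}

\begin{proof}
Write $v=(4\pi\tau)^{-m}e^{-f}$ and set
\[
 \mathcal W=\int\bigl[\tau(R-\tfrac1{12}|\cH|^2+|df|^2)+f-2m\bigr]d\mu_t .
\]
Streets' formula \cite[Proposition 3.12]{St2} gives $\frac d{dt}\mathcal W\geq-\frac16\int|\cH|^2d\mu_t$. At $t=0$, the logarithmic Sobolev inequality of $g_0$ gives $\mathcal W\geq-C$. Hence $\mathcal W\geq-C$ for all $t$, by \eqref{torsion}. Since $\partial_tdV=-(R-\frac14|\cH|^2)dV$ in the Ricci flow gauge, $\mathcal N=\int f\,d\mu_t-m$ satisfies
\[
 \frac d{d\tau}(\tau\mathcal N)=\mathcal W-\frac\tau6\int|\cH|^2d\mu_t .
\]
Integrating from $\tau=0$ and using \eqref{torsion} again, we get $\mathcal N\geq-C$.
\end{proof}

\subsection{The moment map}

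Let $w=y+\ii\theta$ be logarithmic coordinates on the open orbit, with $y\in\ft$ and $K_\nu=\nu\cdot\partial_\theta$. The functions $y$ and $\theta$ are pluriharmonic, hence caloric. The moment map $x$ is defined up to a constant by $\iota_{K_\nu}F=-d\ip{\nu,x}$. It identifies $M/\T$ with a Delzant polytope, and $y\mapsto x$ is a diffeomorphism onto its interior.

\begin{lemma}\label{lem:moment}
The constants can be chosen so that $\Box x=0$. The moment polytope is then $P_t$, with $D_r=\{L_r=0\}$ and $\Box L_r=-2$.
\end{lemma}

\begin{proof}
The orbits are isotropic, so $F=d\operatorname{Im}\sum\zeta_adw_a$ for complex functions $\zeta_a(y)$ with $\operatorname{Re}\zeta=x$. Write $\partial_a=\partial/\partial y_a$. The metric has matrix $G_{a\bar b}=\frac12(\partial_b\zeta_a+\partial_a\bar\zeta_b)$, and $\Delta^C=G^{p\bar q}\partial_p\partial_q$ on invariant functions. The coordinate formula for the Bismut--Ricci form reads
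\[
 -2\rho^B=d\operatorname{Im}\sum\mathcal B_adw_a,\qquad
 \mathcal B_a=2G^{p\bar q}\partial_pG_{a\bar q}-\partial_a\log\det G .
\]
Put $E_a=G^{p\bar q}\partial_a\partial_p\bar\zeta_q$. Then $2G^{p\bar q}\partial_pG_{a\bar q}=\Delta^C\zeta_a+E_a$ and $\partial_a\log\det G=\operatorname{Re}E_a$. Hence $\operatorname{Re}\mathcal B_a=\Delta^Cx_a$, which is the first claim.

Let $z$ be a toric coordinate defining $D_r$. Along $D_r$ the metric is block diagonal by invariance, and $\ip{\nu_r,x}=\mathrm{const}+g_{z\bar z}|z|^2+O(|z|^4)$. So $\Delta^C\ip{\nu_r,x}=2$ on $D_r$, and the second claim follows.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $Dy$ be the derivative of $y$ with respect to $x$. For $\nu\in\ft$ and $e,e'\in\ft^*$,
\begin{gather*}
 g\simeq H(dy,dy)+H(d\theta,d\theta),\qquad dV\simeq dx\,d\theta,\\
 |d\ip{\nu,x}|^2\simeq H(\nu,\nu),\qquad |d\ip{e,y}|^2=|d\ip{e,\theta}|^2\simeq U(e,e),\\
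 \ip{Dy\,e,e}\simeq U(e,e),\qquad \ip{Dy\,e,e'}^2\leq U(e,e)U(e',e').
\end{gather*}
In particular, $y$ is a monotone function of $x$.
\end{lemma}

\begin{proof}
We have $F(Z,JZ)=|Z|^2$ and $|F|\leq C$. For $K,K'$ tangent to an orbit, $|K'|^2=F(K',K+JK')\leq C|K'||K+JK'|$. Thus $|K+JK'|^2\simeq|K|^2+|K'|^2$. Together with $F^m\simeq\omega^m$, this gives the first two lines. The matrix $\partial x/\partial y$ is $F(K_a,JK_b)$. In an $H$-orthonormal basis it is the identity plus a bounded skew matrix. Inverting it gives the last line.
\end{proof}

\section{Proof of Theorem \ref{thm:metric}}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
$|dL_r|^2\leq CL_r$. Consequently $U\geq c\sum_r\nu_r\otimes\nu_r/L_r$.
\end{lemma}

\begin{proof}
Choose $A>4$ such that $f=|dL_r|^2-AL_r\leq0$ at $t=0$. At a positive maximum of $f$ we have $dL_r\neq0$ and $2\nabla^2L_r(\nabla L_r,\cdot)=A\,dL_r$, so $|\nabla^2L_r|\geq A/2$. Then \eqref{bochner} gives $0\leq\Box f\leq-A^2/2+2A<0$, which is impossible. Thus $H(\nu_r,\nu_r)\leq CL_r$. Now use $\ip{\nu_r,e}^2\leq H(\nu_r,\nu_r)U(e,e)$.
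\end{proof}

\subsection{Adapted coordinates}

Fix $0<\tau\leq t_1<T$ and $x_1\in P_{t_1}$. Put $t_0=t_1-\tau$ and $\ell_r=L_r(x_1,t_1)$. Relabel the facets so that, for $i=1,\dots,m$, the normal $\nu_i$ has the least $\ell_r$ among those outside the span of $\nu_1,\dots,\nu_{i-1}$. Let $e_1,\dots,e_m$ be the dual basis. Only finitely many bases occur, and
\begin{equation}\label{greedy}
 \ell_1\leq\dots\leq\ell_m,\qquad \ip{\nu_r,e_i}\neq0\ \Longrightarrow\ \ell_i\leq\ell_r .
\end{equation}
Define
\[
 h_i=\sqrt{\tau(\ell_i+\tau)},\qquad X_i=\frac{\ip{\nu_i,x-x_1}}{h_i},\qquad Y_i=\frac{h_i}\tau\ip{e_i,y},
\]
and let $\cR_\delta=\{|X|\leq\delta,\ t_1-\delta\tau\leq t\leq t_1\}\subset M\times[t_0,t_1]$. By \eqref{greedy},
\begin{equation}\label{LX}
 |\ip{\nu_r,x-x_1}|\leq C|X|\sqrt{\tau(\ell_r+\tau)}\qquad\text{for all }r.
\end{equation}
So there is a uniform $\delta_0\in(0,1)$ such that the ball $|X|\leq\delta_0$ lies in $P_{t_0}^\circ$, and on this ball, for $t\in[t_0,t_1]$,
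\begin{equation}\label{far}
 \ell_r/2\leq L_r\leq4\ell_r\qquad\text{whenever }\ell_r\geq\tau .
\end{equation}
Put $\ip X=\sqrt{1+|X|^2}$. By Lemmas~\ref{lem:moment}, \ref{lem:linear} and \ref{lem:lower}, on $[t_0,t_1]$,
\begin{equation}\label{Xeq}
 \Box X=0,\qquad \tau|dX|^2\leq C\ip X,\qquad \tau|\Box\ip X|\leq C,\qquad
 \tau\bigl|\Box\bigl((X-X')\cdot Y\bigr)\bigr|\leq C .
\end{equation}
Here $X'$ is any constant vector. The last bound holds on the open orbit, where the left side equals $2|\sum_a\ip{dx_a,dy_a}|$. In particular, cutoff functions $\eta(X,t)$ for $\cR_\delta$ satisfy $\tau(|d\eta|^2+|\Box\eta|)\leq C(\delta)$.

\begin{lemma}\label{lem:gradient}
If $f$ is caloric and $|f|\leq A$ on $\cR_\delta$, then $\tau|df|^2\leq C(\delta)A^2$ on $\cR_{\delta/2}$.
\end{lemma}

\begin{proof}
By \eqref{bochner}, $\Box(\eta^2|df|^2)\leq C\tau^{-1}|df|^2$. Apply the maximum principle to $\eta^2|df|^2+C\tau^{-1}|f|^2$.
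\end{proof}

\begin{lemma}\label{lem:barrier}
Let $\delta\leq\delta_0$, and suppose that $|Y|\leq A$ on $\{|X|\leq\delta\}$ at time $t_0$. If $t\in[t_0,t_1]$ and $X'$ represents a point of $P_t$ with $|X'|\leq\delta$, then
\[
 (X-X')\cdot Y\geq-C(1+A)\ip X\qquad\text{on }P_t^\circ .
\]
\end{lemma}

\begin{proof}
We may take $X'$ in $P_t^\circ$, and hence in the interior of all earlier polytopes. On a compact time interval $y-\frac12\sum\nu_r\log L_r$ is bounded. So $(X-X')\cdot Y$ tends to $+\infty$ at the toric divisors, uniformly on $[t_0,t]$. At time $t_0$, monotonicity gives $(X-X')\cdot Y\geq(X-X')\cdot Y(X')\geq-2A\ip X$. By \eqref{Xeq}, the minimum principle applies to $(X-X')\cdot Y+2A\ip X+C(1+A)(t-t_0)/\tau$.
\end{proof}

\subsection{A lemma on monotone maps}

\begin{lemma}\label{lem:monotone}
Let $\Omega\subset\R^m$ be open, bounded and convex. Let $Y:\Omega\to\R^m$ be smooth and monotone, with $|DY|\leq A\operatorname{div}Y$. Let $\mu$ be a probability measure on $\Omega$ such that $Y\in L^1(\mu)$,
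\[
 \int X\,d\mu=0,\qquad \int X\cdot Y\,d\mu\leq A,\qquad
 \int|v\cdot X|\,d\mu\geq A^{-1}\quad\text{for all unit vectors }v .
\]
Then $|Y-Y(0)|\leq C$ on $B_\delta\subset\Omega$, where $\delta$ and $C$ depend only on $A$ and $m$.
\end{lemma}

\begin{proof}
Assume $Y(0)=0$, so that $X\cdot Y\geq0$. Consider the means $\int X\chi\,d\mu$, where $0\leq\chi\leq2$ and $\int\chi\,d\mu=1$. They form a convex subset of $\Omega$. The choice $\chi=1+\frac12\bigl(\operatorname{sgn}(v\cdot X)-\int\operatorname{sgn}(v\cdot X)d\mu\bigr)$ shows that its support function is at least $1/(2A)$. Put $r=1/(8A)$. Given $|X_0|\leq r$, we can therefore choose $\chi$ with mean $2X_0$.

Let $\bar Y=\int Y\chi\,d\mu$ and $E=\int X\cdot Y\chi\,d\mu\leq2A$. By monotonicity,
\[
 E-2X_0\cdot\bar Y=\tfrac12\iint(X-X')\cdot\bigl(Y(X)-Y(X')\bigr)\chi(X)\chi(X')\,d\mu\,d\mu\leq4\int X\cdot Y\,d\mu\leq4A.
\]
Integrating $(X-X_0)\cdot(Y-Y(X_0))\geq0$ against $\chi\mu$ gives $X_0\cdot Y(X_0)\leq E-X_0\cdot\bar Y\leq3A$. By the divergence theorem, $\int_{B_r}|DY|\leq C$. The Poincar\'e inequality then gives $\int_{B_r}|Y-Y_*|\leq C$ for some constant vector $Y_*$.

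Let $|X|\leq r/2$, and let $v$ be the direction of $Y(X)-Y_*$. For $X'\in B_{r/8}(X+rv/4)$,
\[
 \tfrac r8|Y(X)-Y_*|\leq(X'-X)\cdot(Y(X)-Y_*)\leq(X'-X)\cdot(Y(X')-Y_*).
\]
Averaging over $X'$ bounds $|Y(X)-Y_*|$.
\end{proof}

\subsection{The upper bound}

On $[0,T/2]$ the estimate follows from smoothness. Fix $t_1\geq T/2$ and a point $q$ of the open orbit, and let $x_1=x(q,t_1)$. We prove the following for $j=m,m-1,\dots,1$.

\medskip
\noindent$(*_j)$ \emph{There are uniform $\epsilon_j,\delta_j,C>0$ such that $U(e_j,e_j)\leq C/\tau_j$ on the box $\cR_{\delta_j}$ of scale $\tau_j=\epsilon_j\ell_j$.}
\medskip

This suffices, since at $(q,t_1)$ it gives $U(e,e)\leq m\sum_j\ip{\nu_j,e}^2U(e_j,e_j)\leq C\sum_j\ip{\nu_j,e}^2/\ell_j$.

Choose $\epsilon_m\leq1$ with $\epsilon_m\max L_r\leq T/2$. Assume $(*_i)$ for all $i>j$, and if $j<m$ put $\epsilon_j=\min_{i>j}\delta_i\epsilon_i$. We use the coordinates $X,Y$ of scale $\tau=\tau_j$. Let $\mu_t$ be the conjugate heat kernel based at $(q,t_1)$, and put $\mu=\mu_{t_0}$.

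\emph{Step 1. Moments.} By \eqref{Xeq},
\begin{equation}\label{moments}
 \int X\,d\mu=0,\qquad\int|X|\,d\mu\leq C,\qquad\int X\cdot Y\,d\mu\leq C .
\end{equation}
For the last bound, recall that $X\cdot Y$ vanishes at $(q,t_1)$, is bounded below, and tends to $+\infty$ at the divisors. If $\chi$ is smooth, concave, nondecreasing and eventually constant, with $\chi'\leq1$, then $\chi(X\cdot Y)$ is smooth on $M$ and $\Box\chi(X\cdot Y)\geq-C/\tau$. Let $\chi$ increase to the identity.

\emph{Step 2. Concentration in the long orbit directions.} Fix an integer $n_0$ such that $n_0e_i$ is integral for each of the possible bases. For $i>j$ put $\psi_i=1-\cos\ip{n_0e_i,\theta-\theta(q)}$. By \eqref{greedy} and \eqref{far}, $\psi_i$ is smooth on the box in $(*_i)$. There $|d\psi_i|^2+|\Box\psi_i|\leq C/\tau_i$, by $(*_i)$. Let $\eta$ be a spatial cutoff for that box. Then $f=\eta\psi_i+2(1-\eta)\geq\psi_i$ vanishes at $(q,t_1)$, and $|\Box f|\leq C/\tau_i$ on $M\times[t_0,t_1]$. Hence $\int\psi_i\,d\mu\leq C\tau/\tau_i$.

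\emph{Step 3. Spreading in the polytope.} For a unit vector $v$, let $\epsilon=\int|v\cdot X|\,d\mu$ and
\[
 \Theta=|X|+\frac{|v\cdot X|}\epsilon+\sum_{i>j}\frac{\tau_i}\tau\psi_i .
\]
Then $\int\Theta\,d\mu\leq C$. We have $h_i\leq C\tau$ for $i\leq j$, and $h_i\leq C\sqrt{\tau\tau_i}$ for $i>j$. Since $dV\simeq dx\,d\theta$,
\[
 \int e^{-\Theta}dV\leq C\epsilon\prod_ih_i\prod_{i>j}\sqrt{\tau/\tau_i}\leq C\epsilon\tau^m .
\]
Lemma~\ref{lem:entropy} and Jensen's inequality give
\[
 m\log\tau-C\leq\int\Theta\,d\mu+\log\int e^{-\Theta}dV\leq C+\log(\epsilon\tau^m).
\]
Thus $\epsilon\geq c$.

\emph{Step 4. Conclusion.} By Lemma~\ref{lem:linear}, $Y$ is a monotone function of $X$ and $|DY|\leq C\operatorname{div}Y$. We apply Lemma~\ref{lem:monotone} to the pushforward of $\mu$. After a translation of $y$, it gives $|Y|\leq C$ on $\{|X|\leq\delta\}$ at time $t_0$, for a uniform $\delta\leq\delta_0$.

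Take a point of $\cR_{\delta/2}$, and let $X'$ be obtained from $X$ by changing $X_j$ by $\pm\delta/2$. This changes only those $L_r$ with $\ell_r\geq\ell_j\geq\tau$, so $X'$ lies in $P_t$ by \eqref{far}. Lemma~\ref{lem:barrier} gives $|Y_j|\leq C$. Hence $\ip{e_j,y}$ is a smooth, bounded, caloric function on $\cR_{\delta/2}$. Lemmas~\ref{lem:gradient} and \ref{lem:linear} give $(*_j)$ with $\delta_j=\delta/4$. This proves Theorem~\ref{thm:metric}. \qed

\section{The curvature estimate}

Consider a set of divisors with empty intersection. The minimum over $P_t$ of the largest corresponding $L_r$ is piecewise linear on $[0,T]$ and positive on $[0,T)$. So it is at least $\epsilon_0(T-t)$, for some $\epsilon_0\in(0,1)$.

Fix $q\in M$ and $t_1\geq T/2$. Use the adapted coordinates with $x_1=x(q,t_1)$ and $\tau=\epsilon_0(T-t_1)$. The facets with $\ell_r<\tau$ have a common point, so their normals are part of a lattice basis. They are $\nu_1,\dots,\nu_j$ for some $j\geq0$. Put
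\[
 z_i=e^{\ip{e_i,w}}\quad(i\leq j),\qquad z_i=\frac{h_i}\tau\ip{e_i,w}\quad(i>j).
\]
These are holomorphic coordinates on a covering $\C^m$ of $M\setminus\bigcup_{r>j}D_r$.

\begin{proposition}\label{prop:charts}
After a translation of $y$, there are uniform $\delta,\varepsilon>0$ such that:

i) On $\cR_\delta$ we have $L_i\simeq\tau|z_i|^2$ for $i\leq j$, $|Y_i|\leq C$ for $i>j$, and $\tau^{-1}g\simeq\sum|dz_i|^2$.

ii) At time $t_1$, the ball $|z-z(q)|\leq\varepsilon/2$ lies over $\cR_\delta$, and all derivatives of $\tau^{-1}F$ are uniformly bounded on it.
\end{proposition}

\begin{proof}
i) By Theorem~\ref{thm:metric}, \eqref{greedy} and \eqref{far}, we have $U\simeq\sum_{i\leq m}\nu_i\otimes\nu_i/L_i$ on $\{|X|\leq\delta_0\}\times[t_0,t_1]$. So on this set
\begin{equation}\label{chi}
 \tau^{-1}g\simeq\sum_{i\leq j}\chi_i|dz_i|^2+\sum_{i>j}|dz_i|^2,\qquad\chi_i=\frac{L_i}{\tau|z_i|^2}.
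\end{equation}
At time $t_0$ we have $L_i\simeq\ell_i+\tau$ there, so $|DY|\leq C$. Translate $y$ so that $|Y|\leq C$ at that time.

We apply Lemma~\ref{lem:barrier} on $\cR_{\delta_0/2}$, with $X'-X$ along a coordinate axis. For $i>j$ it gives $|Y_i|\leq C$. For $i\leq j$ we may increase $X_i$ by $\delta_0/2$, or decrease it by $cL_i/\tau$. This gives $-C\tau/L_i\leq\log|z_i|\leq C$. Lemma~\ref{lem:gradient}, applied to $z_i$ on the covering, shows that $\tau|dz_i|^2\leq C$. Hence $\chi_i\geq c$ on $\cR_{\delta_0/4}$.

Let $\Lambda=\sum_{i\leq j}|\log(L_i/\tau)|$. From a point of $\cR_{\delta_0/4}$, move $x$ by $c\tau\sum_{i\leq j}e_i$. At the endpoint each $\log|z_i|$, $i\leq j$, is bounded. Integrating $Dy$ along the segment gives $|\log|z_i||\leq C(1+\Lambda)$ at the original point. By \eqref{beta} and \eqref{chi}, for suitable constants the smooth invariant function
\[
 v=\log\det(\tau^{-1}g_{z_i\bar z_l})+C|\beta|^2+C
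\]
satisfies $\Box v\leq0$, $v=\sum\log\chi_i+O(1)$ and $1\leq v\leq C(1+\Lambda)$ on $\cR_{\delta_0/4}$.

Let $\varphi=\sum_{i\leq j}(L_i/\tau)\log(L_i/\tau)$. By Lemma~\ref{lem:lower},
\[
 |\varphi|+\tau|d\varphi|^2\leq C,\qquad\tau\Box\varphi\geq2\Lambda-C .
\]
Let $\eta$ be a cutoff for $\cR_{\delta_0/4}$. The maximum of $\eta^2ve^{-\varphi}$ is not attained on a divisor, because $-L\log L$ has infinite slope at $L=0$. At the maximum, $d\log v=d\varphi-2d\log\eta$, and
\[
 0\leq\tau\Box(\log v+2\log\eta-\varphi)\leq\tau|d\log v|^2+C\eta^{-2}-2\Lambda\leq C\eta^{-2}-2\Lambda .
\]
Hence $\eta^2v\leq C$ there, and so everywhere. Thus $\chi_i\simeq1$ on $\cR_\delta$ with $\delta=\delta_0/8$.

ii) On $\cR_\delta$ we have $|D_zX|\leq C$. Let $\mathbb B$ be the closed ball of small radius $\varepsilon$ about $z(q)$. If $|X(q,t)|\leq\delta/2$, then $\mathbb B$ lies over $\{|X|<\delta\}$ at time $t$. Let $t'\geq t_1-\varepsilon^3\tau$ be the least time such that $|X(q,\cdot)|\leq\delta/2$ on $[t',t_1]$. The comparison principle on $\mathbb B\times[t',t_1]$ gives
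\[
 |X_i-X_i(q,t')|\leq C\varepsilon+2\varepsilon^{-2}\bigl(|z-z(q)|^2+C(t-t')/\tau\bigr).
\]
Evaluating at $(q,t_1)$ yields $|X(q,t')|\leq C\varepsilon<\delta/2$. Hence $t'=t_1-\varepsilon^3\tau$, and Theorem~\ref{thm:JS} applies to the rescaled flow.
\end{proof}

Proposition~\ref{prop:charts} proves Theorem~\ref{thm:main} i), together with the scale-invariant bounds for all derivatives of $\Rm$ and $F$. In these charts $K_{\nu_i}$ is a rotation if $i\leq j$, and a constant field of size $h_i/\tau$ if $i>j$. So $X$ has bounded derivatives, and $|\partial_tX|=|\Delta^CX|\leq C/\tau$ at $(q,t_1)$. Thus, at each point of $M$,
\begin{equation}\label{speed}
 |\partial_tL_r|\leq C\sqrt{1+L_r/(T-t)},\qquad|\nabla K_{\nu_r}|\leq C(T-t)^{-1/2}.
\end{equation}

\section{The blow-up limits}

Fix $x_0\in P_T$, and translate so that $x_0=0$. Put $\lambda=2(T-t)=e^{-2s}$. Facets indexed by a subset of $\cI$ meet in $Q$ exactly when they meet in $P_t$, as one sees by dilating $P_t$ by $\lambda^{-1}$. So $Q$ is a Delzant polyhedron. A lattice complement $\ft'$ to $\ft_\cI$ gives the splitting $M\setminus\bigcup_{r\notin\cI}D_r\cong N\times(\C^*)^k$. Components along $\ft_\cI$ and $\ft'$ carry a double prime and a single prime, respectively.

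Let $y_0(t)$ be the value of $y$ at which $x=0$. On $\widetilde M=N\times\C^k$ define
\[
 \Psi_s(w'',w')=\bigl(w''+y_0'',\ \sqrt\lambda\,w'+y_0'\bigr),\qquad\widetilde F_s=\lambda^{-1}\Psi_s^*F_t .
\]
The moment map of $\widetilde F_s$ is $\tilde x=(x''/\lambda,\,x'/\sqrt\lambda)$. Tildes denote rescaled quantities; in particular $\tilde L_r=\ip{\nu_r,\tilde x''}+1$ for $r\in\cI$.

\subsection{Compactness}

Fix $R$. For $s$ large, Theorem~\ref{thm:metric} gives, on $\{|\tilde x|\leq R\}$ and with constants independent of $R$,
\begin{equation}\label{Utilde}
 \widetilde U\simeq\sum_{r\in\cI}\frac{\nu_r\otimes\nu_r}{\tilde L_r}+|d\tilde x'|^2 .
\end{equation}
This set is covered by a bounded number of the boxes of Proposition~\ref{prop:charts}, and on them the norms $|X|$ and $|Y|$ are comparable to the norms in $\tilde x$ and $\tilde y$. Chaining these boxes from $\tilde x=0$, we find
\begin{equation}\label{ytilde}
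 \Bigl|\tilde y-\tfrac12\sum_{r\in\cI}\nu_r\log\tilde L_r\Bigr|\leq C(R)\qquad\text{on }\{|\tilde x|\leq R\}.
\end{equation}
So, modulo translations in $\theta'$, this set stays in a fixed compact subset of $\widetilde M$. On it the charts of Proposition~\ref{prop:charts} have uniformly controlled transition maps to a fixed finite atlas.

Conversely, let $\tilde x$ be an interior point with $|\tilde x|=R$ large. Write $\tilde x=p+rv$, where $p$ lies in a fixed compact subset of $Q\times\R^k$, $v$ is a unit vector of the recession cone, and $r\geq R-C$. At $p+v$ we have $\tilde L_i\geq\ip{\nu_i,v}\geq0$ for $i\in\cI$, so $\ip{v,\tilde y}\geq-C$ by \eqref{ytilde}. Integrating \eqref{Utilde} along the segment gives $\ip{v,\tilde y}\geq c\log R-C$ at $\tilde x$. But the functions $e^{\ip{v,\tilde y}}$ are uniformly bounded on each compact subset of $\widetilde M$. By connectedness, each compact set lies in $\{|\tilde x|\leq R\}$ for some $R$ and all large $s$.

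The Type I bounds and \eqref{speed} extend these estimates to compact intervals of rescaled time. Hence, for any $s_j\to\infty$, a subsequence of the flows
\[
 \lambda_j^{-1}\Psi_{s_j}^*F_{T+\lambda_jt},\qquad t<0,
\]
converges smoothly on compact sets to a solution $F^\infty_t$ on $\widetilde M$. Its moment map is proper modulo $\theta'$, has image $(-2t)Q\times\R^k$, and satisfies the rescaled form of \eqref{Utilde}. Each time slice has bounded curvature. It is complete, since $|d\tilde x|^2\leq C(1+|\tilde x|)$ and $|d\theta'|\leq C$.

\subsection{Vanishing of the torsion and splitting}

\begin{lemma}\label{lem:split}
$F_t^\infty=\omega_N(t)+F_{\C^k}$, where $\omega_N(t)$ is a KR flow on $N$, and $F_{\C^k}$ is a constant form which depends neither on $t$ nor on the sequence.
\end{lemma}

\begin{proof}
Take conjugate heat kernels based at points with $x=0$, at times tending to $T$. Let $\mu_t$, $t<T$, be a subsequential limit, fixed once and for all. It satisfies \eqref{torsion} on $[0,T)$. By \eqref{LX} and \eqref{Xeq}, $\int|\tilde x|\,d\mu_t\leq C$.

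Push $\mu_t$ forward to $N\times\R^k$, the quotient by the $\theta'$-directions, and rescale. The resulting densities are nonnegative solutions of parabolic equations with smoothly converging coefficients, and they have a definite mass on a fixed compact set. By the Harnack inequality they are locally bounded below. The integral in \eqref{torsion} is scale invariant and its tails tend to zero, so $\cH=0$ in the limit.

Thus the limit metric is K\"ahler and $\beta$ is holomorphic. An invariant holomorphic form on $\widetilde M$ has constant coefficients in the coordinates $w$. Having no poles, it annihilates $\nu_r$ for $r\in\cI$. So it is a constant form on $\C^k$. This applies to $\beta$.

Let $f$ be a linear combination of the components of $x'$, $y'$ and $\theta'$. It is caloric. By Theorem~\ref{thm:metric}, $|df|\leq C$ on a fixed neighborhood of $\{x=0\}$. For a fixed cutoff $\eta(x)$, \eqref{bochner} gives
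\[
 \Box(\eta^2|df|^2)\leq-\eta^2|\nabla^2f|^2+C .
\]
So $\int\eta^2|df|^2d\mu_t$ has a limit as $t\to T$, and $\iint\eta^2|\nabla^2f|^2d\mu_t\,dt<\infty$. In the blow-up, $df$ is therefore parallel, and $|df|^2$ equals this limit.

In particular the components of $dx'$ are invariant parallel forms, hence constant forms on $\C^k$. So for $\nu\in\ft'$, the forms $\iota_{K_\nu}\omega$ and $\iota_{JK_\nu}\omega$ are constant forms on $\C^k$. Since $d\omega=0$, this gives the splitting. The inner products of $dx',dy',d\theta'$ determine the flat metric and the forms $\iota_{K_\nu}F$. These determine $F_{\C^k}$.
\end{proof}

\subsection{The Ding functional}

We use the theorem of Cordero-Erausquin--Klartag \cite{CK}: a finite convex function $\psi$ on $\R^n$ with $\int e^{-\psi}dy=1$ is determined up to translation by its moment measure $(\nabla\psi)_*(e^{-\psi}dy)$.

Let $\rho$ be the probability density on $Q$ proportional to $e^{\ip{\xi,x}}$. Since $Q$ contains no line and $0\in Q^\circ$, the vector $\xi$ exists and is unique. The density $\rho$ decays exponentially and has barycenter $0$.

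\begin{proposition}\label{prop:limit}
As $s\to\infty$, $\widetilde F_s\to F_\infty=\omega_{\KRS}+F_{\C^k}$ smoothly on compact sets. Here $\omega_{\KRS}$ depends only on $Q$, and
\begin{equation}\label{soliton}
 \Ric(\omega_{\KRS})=\omega_{\KRS}+\tfrac12dd^c\ip{\xi,x}.
\end{equation}
\end{proposition}

\begin{proof}
Consider a limit flow, and put $-2t=e^{-2s}$, $s\in\R$. Write $e^{2s}\omega_N(t)=dd^c\phi$ on the open orbit, with $\nabla\phi(\ft_\cI)=Q^\circ$. After adding a function of $s$,
\[
 \partial_s\phi=\log\det D^2\phi+2\phi=:f .
\]
Let $u$ be the Legendre transform of $\phi$, and put
\[
 Z=\int e^{-2\phi}dy,\qquad\mathcal D(s)=\int_Qu\rho\,dx-\tfrac12\log Z .
\]
The value of $\mathcal D$ is unchanged when an affine function is added to $u$. Let $\hat u$ be $u$ minus its tangent plane at $0$, and let $\hat\phi$ be its Legendre transform. With $L_r=\ip{\nu_r,x}+1$, \eqref{Utilde} gives, uniformly in $s$,
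\begin{equation}\label{uQ}
 \hat u\simeq\sum_{r\in\cI}(L_r\log L_r-L_r+1),\qquad
 \ip{x,\nabla\hat u}\simeq\sum_{r\in\cI}(L_r-1)\log L_r .
\end{equation}
So $\hat\phi$ lies between two fixed finite coercive convex functions, and $\mathcal D$ is bounded on $\R$.

The image of $Z^{-1}e^{-2\phi}dy$ under $\nabla\phi$ has density $\varpi=e^{-f}/Z$ on $Q$. Integration by parts in $y$ shows that $\varpi$ has barycenter $0$ and that $\int\ip{x,\nabla\hat u}\varpi\,dx\leq m$. By \eqref{Utilde} and \eqref{uQ}, $|f|\leq C(1+\ip{x,\nabla\hat u})$, locally uniformly in $s$. Hence $\mathcal D$ is locally Lipschitz, and for almost every $s$,
\[
 \mathcal D'=\int_Qf(\varpi-\rho)\,dx=-\int_Q(\varpi-\rho)\log\frac\varpi\rho\,dx\leq0 .
\]
The second equality holds because $\log\rho$ is affine and the two barycenters agree.

Choose sequences $s\to\pm\infty$ along which $\mathcal D'\to0$. Along them $\varpi\to\rho$ in $L^1$, by Pinsker's inequality. Along subsequences, $\hat\phi$ converges locally uniformly to finite convex functions $\phi_\pm$. By dominated convergence, $\nabla\phi_\pm$ sends the normalized measure $e^{-2\phi_\pm}dy$ to $\rho\,dx$. By \cite{CK}, $\phi_+$ and $\phi_-$ agree up to a translation and a constant. So, by \eqref{uQ} and dominated convergence, $\mathcal D$ has the same limit at both ends. It is therefore constant, and $\varpi=\rho$ for all $s$. This is \eqref{soliton}.

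Finally, \cite{CK} and the normalization $\nabla\phi(0)=0$ at $s=0$ determine $\omega_N(-\frac12)$ uniquely. With Lemma~\ref{lem:split}, all subsequential limits agree.
\end{proof}

\begin{remark}\label{rem:points}
Let $q\in M$. By \eqref{speed}, $x(q,t)$ converges to some $x_0\in P_T$, and $|x(q,t)-x_0|\leq C\sqrt{T-t}$. For $r\in\cI$, the derivative of $\sqrt{L_r+T-t}$ is $O((T-t)^{-1/2})$, so $L_r\leq C(T-t)$ at $q$. Thus $\tilde x(q,t)$ stays bounded. Every Type I blow-up limit based at $q$ is therefore the soliton $N\times\C^k$ attached to $x_0$.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

It remains to prove the rates. In the limit flow, $x'$ is a linear function of $y'$ which does not depend on $t$. Hence $\partial_sy_0'=o(\sqrt\lambda)$, and $y_0'$ converges. We take its limit as the origin of $y'$, so that $y_0'=o(\sqrt\lambda)$. We now redefine
\[
 \Psi_s(w'',w')=(w''+a(s),\sqrt\lambda\,w'),
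\]
where $a(s)=y_0''+o(1)$ is chosen so that $\tilde x''=0$ at $w=0$. Proposition~\ref{prop:limit} still holds.

\subsection{The linearized flow}

Let $V=\xi\cdot\partial_{y''}-y'\cdot\partial_{y'}-\theta'\cdot\partial_{\theta'}$. This is a real holomorphic vector field on $\widetilde M$. For the limit metric, $V=\nabla\log\mathfrak m$ with $\mathfrak m=e^{\ip{\xi,x''}-|w'|^2/2}$, and $\Ric=g+\nabla V$.

For $dF=0$, the flow is a parabolic system. Its $(1,1)$-part is driven by the second Chern--Ricci form and a term quadratic in $\cH$ \cite{ST1}, and its $(2,0)$-part is given in \eqref{beta}. A closed solution $S$ of the linearized flow therefore satisfies
\begin{equation}\label{Sineq}
 \Box|S|^2\leq C\bigl(|\Rm|+|\nabla\cH|+|\cH|^2\bigr)|S|^2\leq C_0\lambda^{-1}|S|^2 .
\end{equation}
Along a KR flow, the linearization is the Hodge heat equation $\partial_tS=-\Delta_dS$. In self-similar coordinates on the limit flow it becomes $\partial_sS=\cA S$, where by the Weitzenb\"ock formula
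\begin{equation}\label{A}
 \cA=-\Delta_d+2+\cL_V=\Delta+\nabla_V+\mathsf R .
\end{equation}
Here $\mathsf R$ is a multiple of the curvature operator. It is bounded and symmetric, with image in $\Lambda^{1,1}N$. So $\cA$ is self-adjoint on $L^2(\mathfrak m\,dV)$. Its spectrum is discrete, since $\operatorname{div}V$ is bounded and $|V|^2=-2\ip{\xi,x''}+|w'|^2+O(1)$ is proper. Fix $\alpha\in(0,1)$ such that $\cA$ has no eigenvalue in $[-\alpha,0)$.

Let $\cV_\infty$ be spanned by the constant real two-forms on $\C^k$ and the forms $dd^c\ip{\nu,x''}=\cL_{\nu\cdot\partial_y}F_\infty$, $\nu\in\ft_\cI$. Below, ``invariant'' refers to the torus of $N$.

\begin{lemma}\label{lem:liouville}
Let $S$ be an exact invariant solution of $\partial_sS=\cA S$ on $\widetilde M\times(-\infty,0]$, with $|S|\leq Ce^{-\alpha s}(1+|x''|+|w'|)^p$. Then $S$ is independent of $s$ and lies in $\cV_\infty$.
\end{lemma}

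\begin{proof}
By the eigenfunction expansion, $S$ is a finite sum of terms $e^{\mu s}S_\mu$, with $\cA S_\mu=\mu S_\mu$ and $\mu\geq0$. Each $S_\mu$ is a linear combination of time slices of $S$. So it is exact and invariant, and has polynomial growth.

On the orthogonal complement of $\Lambda^{1,1}N$ we have $\cA=\Delta+\nabla_V\leq0$. The corresponding component of $S_\mu$ is therefore parallel, and it vanishes unless $\mu=0$. Its $(2,0)$-part and its contractions with constant vectors of $\C^k$ are parallel and invariant. As in Lemma~\ref{lem:split}, this component is a constant form on $\C^k$.

The remaining component is closed, so it is an exact invariant $(1,1)$-form on $N$. Write it as $dd^c\varphi$, with $\varphi$ smooth and invariant. Its moment map $\partial\varphi/\partial y$ has polynomial growth. Integrating along rays of $Q$ and using \eqref{Utilde}, we get $|\varphi|\leq C(1+|x|)^{p'}(1+\sum|\log L_r|)$. Thus $\varphi\in L^2(\rho\,dx)$.

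We have $\cA\,dd^c\varphi=dd^c(\Delta_\xi+2)\varphi$, and invariant pluriharmonic functions on $N$ are constant. So, after subtracting its mean, $\varphi$ satisfies $-\Delta_\xi\varphi=(2-\mu)\varphi$. Futaki's weighted Bochner formula \cite{Fut}, which extends to $L^2$ eigenfunctions on complete $N$ by cutoffs, says that $\int|\nabla^{2,0}\varphi|^2\rho$ is a positive multiple of $-\mu\int|d\varphi|^2\rho$. Hence either $\varphi=0$, or $\mu=0$ and $\nabla\varphi$ is holomorphic. In the second case $\varphi=\ip{\nu,x''}$ for some $\nu$.
\end{proof}

\subsection{Proof of part ii)}

Lift $F_t$ to $\widetilde M$. The scaling and biholomorphism invariance of \eqref{flow} show that
\[
 S=2F+\lambda\,\partial_tF+\cL_VF
\]
solves the linearized flow. It is exact, because $[F_t]=2\pi\lambda c_1(N)$ on $\widetilde M$. By \eqref{soliton}, $\lambda^{-1}\Psi_s^*S\to0$ on compact sets.

Further exact invariant solutions are the forms $\cL_ZF$, where $Z=\nu\cdot\partial_{y''}$ or $Z$ is a complex linear vector field on $\C^k$, and the real parts of constant $(2,0)$-forms on $\C^k$. Their rescalings converge, and the limits span $\cV_\infty$. Choose a space $\cV$ of such solutions which is mapped isomorphically onto $\cV_\infty$. For $\Sigma\in\R S+\cV$, let $|\Sigma|_*$ be the norm of its coefficients.

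\emph{Step 1. A weighted maximum principle.} We work on $\mathcal U=\{|x|\leq\epsilon\}\subset\widetilde M$ for $s$ large, with $\epsilon$ so small that $L_r\geq c$ there for $r\notin\cI$. Put
\[
 W=\bigl(1+|\tilde x|^2+|\theta'|^2/\lambda\bigr)^{1/2}.
\]
The functions $x$ and $\theta'$ are caloric, and $\lambda|d\tilde x|^2+|d\theta'|^2\leq CW$. So $\lambda\Box W^{2p}\geq(2p-C_p/W)W^{2p}$. Fix $p\geq3$ with $2p\geq C_0+3$, and define $\|\Sigma\|_s=\sup_{\mathcal U}W^{-p}|\Sigma|$.

On $\mathcal U$, Theorem~\ref{thm:metric} bounds $y'$, $dy'$, $d\theta'$ and $K_\nu$. With \eqref{speed} and the Type I bounds, this gives $|\Sigma|\leq C|\Sigma|_*\lambda^{-1/2}W$. So $W^{-p}|\Sigma|$ tends to zero as $|\theta'|\to\infty$. On $\partial\mathcal U$ we have $W\geq c\lambda^{-1/2}$, so $W^{-p}|\Sigma|\leq C|\Sigma|_*e^{-s}$ there. At an interior spatial maximum of $\mathcal Q=W^{-2p}|\Sigma|^2$, \eqref{Sineq} gives $\partial_s\mathcal Q\leq(-3+C_p/W)\mathcal Q$. With $R=C_p$, we obtain for $s_0\leq s_1$
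\begin{align}
 \|\Sigma\|_{s_1}&\leq C\|\Sigma\|_{s_0}+C|\Sigma|_*e^{-s_0}\qquad\text{if }s_1\leq s_0+1,\label{growth}\\
 e^{s_1}\|\Sigma\|_{s_1}&\leq e^{s_0}\|\Sigma\|_{s_0}+\sup_{s_0\leq s\leq s_1}\,e^s\sup_{W\leq R}|\Sigma|+C|\Sigma|_* .\label{outer}
\end{align}
The sets $\Psi_s^{-1}\{W\leq R\}$ stay in a compact subset of $\widetilde M$. So \eqref{outer} and local convergence show that $\|S\|_s\to0$, and that $\|\Sigma\|_s\simeq|\Sigma|_*$ for $\Sigma\in\cV$ and $s$ large.

\emph{Step 2. Decay of $S$.} Choose $\Sigma_s\in\cV$ realizing $n(s)=\min_{\Sigma\in\cV}\|S-\Sigma\|_s$. Then $\Sigma_s\to0$, and by \eqref{growth},
\begin{equation}\label{drift}
 |\Sigma_{s'}-\Sigma_s|_*\leq C(n(s)+e^{-s})\qquad(s\leq s'\leq s+1).
\end{equation}
Suppose that $e^{\alpha s}n(s)$ is unbounded. Choose $s_j\to\infty$, with $n_j=n(s_j)$, such that $e^{\alpha s_j}n_j\to\infty$ and $n(s)\leq2e^{\alpha(s_j-s)}n_j$ for $s\leq s_j$. Summing \eqref{drift}, we see that $S_j=(S-\Sigma_{s_j})/n_j$ satisfies
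\[
 \|S_j\|_s\leq Ce^{\alpha(s_j-s)}\qquad(s\leq s_j).
\]
Rescale at $s_j$. By interior parabolic estimates, a subsequence converges to a solution as in Lemma~\ref{lem:liouville}, hence to an element of $\cV_\infty$. Let $\Sigma$ be the corresponding element of $\cV$. Apply \eqref{outer} to $S_j-\Sigma$ on $[s_j-A,s_j]$. This gives
\[
 1\leq\|S_j-\Sigma\|_{s_j}\leq Ce^{-(1-\alpha)A}+o(1)+Ce^{-s_j}/n_j ,
\]
which fails for $A$ and $j$ large. So $n(s)\leq Ce^{-\alpha s}$. Summing \eqref{drift} from $s$ to infinity gives $|\Sigma_s|_*\leq Ce^{-\alpha s}$. Hence $\widetilde S=\lambda^{-1}\Psi_s^*S$ is $O(e^{-\alpha s})$ on compact sets, and by interior estimates so are its derivatives.

\emph{Step 3. Integration.} We have
\[
 \partial_s\widetilde F_s=\widetilde S+\cL_{(\dot a-\xi)\cdot\partial_y}\widetilde F_s,\qquad
 \partial_s\tilde x''=\mathbf m+(\dot a-\xi)\cdot\partial_y\tilde x'' ,
\]
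where $d\ip{\nu,\mathbf m}=-\iota_{K_\nu}\widetilde S$ for $\nu\in\ft_\cI$. For $r\in\cI$, the function $\ip{\nu_r,\tilde x''}$ equals $-1$ on $D_r$, so $\ip{\nu_r,\mathbf m}$ vanishes there. Thus $\mathbf m=O(e^{-\alpha s})$ on compact sets. At $w=0$ we have $\partial_s\tilde x''=0$, and $\partial\tilde x''/\partial y''$ is uniformly invertible. Hence $|\dot a-\xi|\leq Ce^{-\alpha s}$. It follows that $a(s)=a+s\xi+O(e^{-\alpha s})$ for some $a$, and that $\partial_s\widetilde F_s=O(e^{-\alpha s})$ in $C^l_{\rm loc}$. This proves ii). \qed

\subsection{Proof of part iii)}

Now $a_r=1$, $T=\frac12$, $P_T=\{0\}$ and $N=M$. We absorb $\gamma_a$ into $\omega_{\KRS}$. By ii), the exact invariant form $\eta=\gamma_{s\xi}^*\widehat F_s-\omega_{\KRS}$ is $O(e^{-\alpha s})$ in every $C^l$. It satisfies
\begin{equation}\label{eta}
 \partial_s\eta=\cA\eta+\mathcal E,\qquad\|\mathcal E\|_{C^l}\leq C_l\|\eta\|_{C^{l+2}}^2 .
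\end{equation}

We determine the top of the spectrum of $\cA$, which preserves types. On $(2,0)$-forms consider the nonpositive operators
\[
 \Delta'=2g^{\bar ji}\nabla_i\nabla_{\bar j}+2\nabla_{V^{0,1}},\qquad
 \Delta''=2g^{\bar ji}\nabla_{\bar j}\nabla_i+2\nabla_{V^{1,0}}.
\]
By \eqref{A}, $\cA=\frac12(\Delta'+\Delta'')$. On invariant $(2,0)$-forms $\cL_V=2\nabla_{V^{0,1}}$, so \eqref{beta} gives $\cA=\Delta'+2$. Hence $\cA=\Delta''-2\leq-2$ on such forms. An exact invariant eigenform with eigenvalue greater than $-2$ is therefore $dd^c\varphi$, with $\varphi$ an invariant eigenfunction of $\Delta_\xi$. As in Lemma~\ref{lem:liouville}, its eigenvalue is either $0$ or at most $2-\Lambda_*$. So the spectrum of $\cA$ on exact invariant forms lies in $\{0\}\cup(-\infty,-\kappa]$.

Suppose that $\eta=O(e^{-\alpha's})$ in all Sobolev norms, with $2\alpha'\neq\kappa$. Apply Duhamel's formula to \eqref{eta}, integrating the kernel component from $s=\infty$. Since $\cA$ is self-adjoint, the exponent improves to $\min\{2\alpha',\kappa\}$. Finitely many such steps give $\eta=O(e^{-\kappa s})$.

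It remains to prove optimality for $m\geq2$. Suppose first that $\kappa=2$. There are invariant structures of symplectic type in $2\pi c_1(M)$ with nonzero Poisson tensor $\sigma=[I,J]g^{-1}$, and $\sigma_s=e^{-2s}\sigma_0$ along the normalized flow \cite{ASU}. The tensor $\sigma_0$ is $\T^\C$-invariant, and $|\sigma|\leq C|\beta|$. So $\sup|\beta|\geq ce^{-2s}$ after any pullback by $\T^\C$ which makes the flow converge.

Suppose next that $\kappa=\Lambda_*-2<2$. Let $\eta_1=dd^c\varphi_1$, where $\varphi_1$ is an invariant eigenfunction for $\Lambda_*$. The standard construction of the stable manifold \cite[Section 9.1]{Lun} gives an invariant K\"ahler solution of \eqref{eta} with $\eta=e^{-\kappa s}\eta_1+o(e^{-\kappa s})$. The form $\eta_1$ is orthogonal to $\cV_\infty$, which is the tangent space of the $\T^\C$-orbit of $\omega_{\KRS}$. So this solution stays at distance at least $ce^{-\kappa s}$ from the orbit. This completes the proof of Theorem~\ref{thm:main}. \qed

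\end{document}
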